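# Double exponential merging of Euler vortex patches in the plane without an external strain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a solution of the unforced 2d Euler equation on the plane that consists of four smooth disjoint patches. Two of them approach each other like $\exp(-ce^t)$ for all time and form right-angle corners, while their curvature grows double exponentially. The rate of merging is optimal. We prove the same for two patches alone in a constant linear strain.

## 1. Introduction and statement of the results

We identify $\mathbb R^2$ with $\mathbb C$, write $z=x+iy$, and consider
$$\theta_t+(u+S)\cdot\nabla\theta=0,\qquad u=\pi\nabla^\perp\Delta^{-1}\theta,\qquad \nabla^\perp=(-\partial_y,\partial_x).\tag{1.1}$$
The strain $S$ is a given incompressible field, and $S=0$ is the Euler equation. The factor $\pi$ makes our rates comparable with those of [7]. Bounded compactly supported vorticity produces a unique global weak solution [12], and smooth patches remain smooth [2, 3].

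Denisov [7] showed that for every $\delta\in(0,1)$ two centrally symmetric patches of vorticity one can approach each other like $\exp(-e^{\delta t})$, and that they cannot do so faster than $\exp(-Ce^t)$. His model was the singular cross of Bahouri and Chemin [1]. The construction needs a strain, which is the error of an approximate solution and is only shown to be log-Lipschitz with $|S|\lesssim|z|$. He asked whether $S$ can be smooth, in which case one might regard it as the flow of another patch. He also pointed out the difficulty of removing $S$ altogether.

Double exponential growth without forcing was later obtained with the help of a solid boundary. See Kiselev and Šverák [11] for the disk, Zlatoš [13] for the maximal rate on the half-plane, and Kiselev and Li [10] for the curvature of patches in a disk. On the whole plane, compactly supported smooth vorticity can have linear [5] and superlinear [9] gradient growth. Chen and Zhang [4] recently obtained double exponential growth on the plane, but for vorticity that is not integrable and velocity that is unbounded. To our knowledge, double exponential merging or curvature growth was not known for any unforced family of smooth bounded disjoint patches in the plane.

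Here we remove the strain and reach the endpoint $\delta=1$. Let $\mathbb C^+=\{y>0\}$ and $Q=\{x>0,\,y>0\}$, and let $\Omega^*$ be the reflection of $\Omega$ in the real axis.

**Theorem 1.1.** *There are a number $\varpi<0$ and bounded simply connected domains $\Omega(0),D(0)$ with $C^\infty$ boundaries, whose closures are disjoint and lie in $\mathbb C^+$, such that the solution*
$$\theta=\chi_{\Omega(t)}-\chi_{\Omega^*(t)}+\varpi\,(\chi_{D(t)}-\chi_{D^*(t)})$$
*of (1.1) with $S=0$ has the following properties.*

*(a) For some $C_1,C_2>0$ and all $t\ge0$,*
$$\exp(-C_1e^t)\le\operatorname{dist}(\Omega(t),\Omega^*(t))\le\exp(-C_2e^t).$$

*(b) The maximal curvature of $\partial\Omega(t)$ is at least $\exp(C_2e^t)$.*

*(c) There is a real function $\xi(t)$ such that, for every $\delta\in(1/2,1)$, the sets $\exp(e^{\delta t})(\Omega(t)-\xi(t))$ converge to $Q$ locally in measure as $t\to\infty$.*

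*(d) $D(t)$ stays at distance at least $1$ from $\Omega(t)$ and converges, up to translations, to a travelling patch.*

**Theorem 1.2.** *For every sufficiently large $M$ there is a bounded simply connected $C^\infty$ domain $\Omega(0)$, with closure in $\mathbb C^+$, such that the solution $\chi_{\Omega(t)}-\chi_{\Omega^*(t)}$ of (1.1) with $S=2M(x,-y)$ satisfies (a), (b) and (c).*

**Remark 1.** In Theorem 1.2 one may cut off the stream function of $S$ outside a growing disk that contains the patches. The resulting strain is odd, compactly supported at each time, and $O(|z|)$. All its spatial derivatives of positive order are bounded uniformly in time.

**Remark 2.** Our merging patches are mirror images of opposite signs, whereas those of [7] are centrally symmetric and of the same sign. We use the mirror symmetry in an essential way, since it fixes the axes of the strain at all scales. Thus Theorem 1.2 answers Denisov's question for the mirror pair, not for the centrally symmetric one.

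We first explain why the rate cannot be improved. For $\omega$ on $\mathbb C^+$, the stream function and the velocity of its odd extension are
$$\psi[\omega](z)=\frac12\int\log\Big|\frac{z-z'}{z-\bar z'}\Big|\,\omega(z')\,dz',\qquad u[\omega]=\nabla^\perp\psi[\omega].$$
Then $-u_2[\omega]/y=\int K(z,z')\omega(z')\,dz'$, where
$$K=\frac{2(x'-x)y'}{|z-z'|^2|z-\bar z'|^2},\qquad |K|\le\frac{2y'}{|z-z'||z-\bar z'|^2}\le\frac2{|z-z'||z-\bar z'|}.\tag{1.2}$$
Scaling and polar coordinates give, for $R\ge2y$,
$$\int_{Q\cap\{|z'|<R\}}K(iy,z')\,dz'=\log(R/y)+\mathrm{const}+O(y/R).\tag{1.3}$$

**Lemma 1.1.** *Suppose that $\Omega(t)\subset\mathbb C^+$ has bounded area and is transported by $u[\chi_{\Omega(t)}]+S$, where $|S_2|\le Cy$ on $\Omega(t)$. If $\operatorname{dist}(\Omega(0),\mathbb R)>0$, then $\operatorname{dist}(\Omega(t),\mathbb R)\ge\exp(-C_1e^t)$.*

*Proof.* Let $y\le1$. The kernel $K$ is negative for $x'<x$ and bounded for $|z'-x|>2$. By (1.3), the quantity $s=\log(1/y)$ satisfies $\dot s\le s+C$ along trajectories. ∎

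The proof of the theorems closes a fixed point argument of the kind proposed in [7]. We place an arc of $\partial\Omega(0)$ exactly on the stable manifold of a trajectory lying on the real axis. This manifold depends on the whole future, so the arc is found by integrating from $t=\infty$, as in the Lyapunov–Perron method. The arc then plays the role of the solid boundary in [11]. Beyond its ends, $\partial\Omega$ separates from the manifold with contact of infinite order, as it does in [7].

Once a piece of the boundary has separated, we no longer follow it and only confine it by barriers. The pair $D,D^*$ supplies the strain at unit scale through its rear stagnation point. It also leaves the discarded vorticity behind, so that this vorticity never returns. The rear stagnation point of a dipole was used to create small scales in [5], and solutions asymptotic to travelling pairs were constructed from $t=\infty$ in [6].

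Our method leaves the following question unanswered.

**Open problem.** *Can (a) hold with $S=0$ for only two patches, in particular for a centrally symmetric pair of the same sign?*

Section 2 treats the travelling pair. Section 3 recovers the arc from the velocity on it, and Section 4 recovers the velocity from the arc. Section 5 proves the theorems, and the appendix contains a singular integral estimate.

The parameters $a,A,\epsilon,M,L$ are fixed in this order, with $a,\epsilon$ small and the others large. We put $\eta=5e^{-L}$. Constants $c,C$ do not depend on $\epsilon,M,L$.

## 2. Velocity field generated by the travelling pair

### 2.1. The steady pair

Let $\mathcal X^k_\rho$, $k=0,1$, be the Banach algebra of $2\pi$-periodic functions with norm $\sum_n(1+|n|)^ke^{\rho|n|}|\hat f_n|$. If $Z(\vartheta)$ is the positively oriented boundary of $D$, then
$$u[\chi_D](z)=-\frac12\oint\log|z-Z|\,dZ-\frac12\oint\log|z-\bar Z|\,d\bar Z .$$
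Write
$$\log|Z(\vartheta+\beta)-Z(\vartheta)|=\log|e^{i\beta}-1|+\log|Z_\beta(\vartheta)|,\qquad Z_\beta=\frac{Z(\vartheta+\beta)-Z(\vartheta)}{e^{i\vartheta}(e^{i\beta}-1)}.$$
The maps $Z\mapsto Z_\beta$ are bounded from $\mathcal X^1_\rho$ to $\mathcal X^0_\rho$, uniformly in $\beta$. Expanding the logarithms, we see that the flux
$$u[\chi_D](Z)\cdot(-iZ')=-\partial_\vartheta\,\psi[\chi_D](Z)\tag{2.1}$$
is a convergent power series from $\mathcal X^1_\rho$ to $\mathcal X^0_\rho$ near any embedded analytic curve in $\mathbb C^+$, if $\rho$ is small.

Travelling pairs of small patches were constructed by Hmidi and Mateu [8]. We repeat their desingularization in these spaces. Take $Z=i+ae^{i\vartheta}(1+r)$, where $r$ is real, $r(\pi-\vartheta)=r(\vartheta)$ and $\hat r_0=\hat r_{\pm1}=0$. The patch travels with speed $aw$ if
$$a^{-2}\partial_\vartheta\big[\psi[\chi_D](Z)+aw\operatorname{Im}Z\big]=0.$$
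The left side is analytic in $(a,r,w)$ near $0$, where it vanishes. Its derivative in $(r,w)$ at that point is
$$(r,w)\mapsto\partial_\vartheta\big[\tfrac\pi2(1-|\partial|^{-1})r+w\sin\vartheta\big].$$
This is an isomorphism onto the functions in $\mathcal X^0_\rho$ that are odd under $\vartheta\mapsto\pi-\vartheta$. The implicit function theorem gives an analytic travelling patch $D_*$ with $r=O(a)$.

Give it the vorticity $\varpi=-8M/|D_*|$. Its speed $w_*$ is the average over $D_*$ of the field of the mirror patch. Hence, as $a\to0$,
$$w_*=-2M+o(M),\qquad \varpi u[\chi_{D_*}](z)=-\frac{8M}{1+\bar z^2}+o(M),\tag{2.2}$$
uniformly with derivatives in $x\ge1/2$. So the velocity on the real axis equals $w_*$ at a point $x_*=\sqrt3+o(1)$, and its derivative there is $m_*=\sqrt3M+o(M)$.

On $\partial D_*$ the relative velocity is tangent and does not vanish. We therefore choose an analytic parametrization $Z_*$ in which it equals $\Theta Z_*'$, with $\Theta$ constant. Then $\Theta=\frac{\pi\varpi}2(1+o(1))$ and $(Z_*-i)/a\to e^{i\vartheta}$ in $C^2$.

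### 2.2. The linearized flow

Put $\nu=-iZ_*'/|Z_*'|^2$. We describe nearby domains $D_h$ by
$$Z=Z_*+h_1\nu,\qquad h_1+\tfrac12h_1^2\,\nu\cdot(-i\nu')=h,$$
so that $Z_t\cdot(-iZ_\vartheta)=h_t$. The linearization of $\varpi\psi[\chi_{D_h}](Z)+w_*\operatorname{Im}Z$ at $h=0$ is the symmetric operator
$$Bh=\Theta h+\frac\varpi2\int\log\Big|\frac{Z_*(\vartheta)-Z_*(\vartheta')}{Z_*(\vartheta)-\overline{Z_*(\vartheta')}}\Big|\,h(\vartheta')\,d\vartheta'.$$
Let $y_*=\operatorname{Im}Z_*$. Invariance under horizontal translations gives $By_*'=0$.

Let $\Pi$ be the orthogonal projection onto $\{1,y_*'\}^\perp$ in $L^2$, and put
$$\mathcal L=-\Pi\partial_\vartheta B,\qquad \mathcal L_0=-\partial_\vartheta\big(\Theta-\tfrac{\pi\varpi}2|\partial|^{-1}\big).$$
The operator $\mathcal L_0$ is a skew-adjoint Fourier multiplier, and $\mathcal L-\mathcal L_0$ has a real-analytic kernel.

**Lemma 2.1.** *There is $\rho_1>0$ such that, for $f\in\operatorname{ran}\Pi$, the $n$-th Fourier coefficient of $(e^{\tau\mathcal L}-e^{\tau\mathcal L_0})f$ is at most $C_M|\tau|^{1/2}e^{-\rho_1|n|}\|f\|_{L^2}$.*

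*Proof.* We have $\mathcal Lh=-\partial_\vartheta Bh+\mathrm{const}\cdot y_*'$ and $By_*'=0$. Hence the linear flow conserves $\langle Bh,h\rangle$ and $\langle h,y_*\rangle$.

As a form on functions of mean zero, $B/\Theta=1-|\partial|^{-1}+o(1)$. Also $(y_*-1)/a\to\sin\vartheta$ and $y_*'/a\to\cos\vartheta$. Thus, for small $a$,
$$\langle Bh,h\rangle/\Theta+a^{-2}\langle h,y_*\rangle^2\sim\|h\|_{L^2}^2\quad\text{on }\operatorname{ran}\Pi,$$
and the group is bounded there. The coefficient in question is therefore at most $C\|f\|_{L^2}$. By Duhamel's formula it is also at most $C_M|\tau|e^{-2\rho_1|n|}\|f\|_{L^2}$. Take the geometric mean. ∎

### 2.3. The pair in the field of a receding patch

Call $\omega(z,t)$ *admissible* if $0\le\omega\le1$, $\int\omega\,dz\le\eta^2$, and $\omega(\cdot,t)$ is supported in a bounded part of
$$\mathcal T(t)=\{x\ge-\eta,\ 0<y\le\eta e^{x-t}\}.$$
Put $\kappa(t)=\min\{1,\eta/\!\int y\omega\,dz\}$. On $\mathcal T(t)$ either $x\ge t/2$ or $y\le\eta e^{-t/2}$, so
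$$\kappa\int\frac{y\,\omega}{(1+|z|)^3}\,dz\le C\eta(1+t)^{-3}.\tag{2.3}$$

We work in the frame of a trajectory on the real axis. In this frame the strong patch is $D_h-x_0(t)$, and we solve
$$\begin{aligned}h_t&=-\partial_\vartheta\big[\varpi\psi[\chi_{D_h}](Z)+\kappa\psi[\omega](Z-x_0)+w\operatorname{Im}Z\big],\\ \dot x_0&=\varpi u_1[\chi_{D_h}](x_0)+u_1[\omega](0)-w.\end{aligned}\tag{2.4}$$
The speed $w(t)$ is determined by the condition $h\in\operatorname{ran}\Pi$. When $\kappa=1$, the first equation is the Euler equation for $\partial D$, by (2.1). The field of the pair in our frame is
$$v^0(z,t)=\varpi\big(u[\chi_{D_h}](z+x_0)-u[\chi_{D_h}](x_0)\big).$$

**Lemma 2.2.** *Let $\eta$ be small depending on $M$. For every admissible $\omega$, system (2.4) has a solution with $h$ analytic in $\vartheta$ and*
$$\|h(t)\|_{C^2}\le C_M\eta(1+t)^{-3/2},\qquad|x_0-x_*|\le C_M\eta .$$
*If $\omega_j(t)\rightharpoonup\omega(t)$ for each $t$, with supports bounded locally uniformly in $t$, then the corresponding fields $v^0$ converge locally uniformly. The field $v^0$ is antiholomorphic in $x>-1$, real on $\mathbb R$, and satisfies*
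$$v^0=m(t)\bar z+O(M|z|^2)\quad(|z|\le\tfrac12),\qquad \tfrac32M\le m(t)\le2M,\tag{2.5}$$
$$v^0_1-v^0_2/y\ge M/2\qquad(x\ge-2\eta,\ 0<y\le2\eta e^x),\tag{2.6}$$
$$|v^0_2|\le CMy(1+|z|)^{-3}\qquad(x\ge-1,\ y>0).\tag{2.7}$$

*Proof.* Write $w=w_*+\kappa u_1[\omega](-x_0)+w_1$ and
$$f(z)=\kappa\big(\psi[\omega](z-x_0)+u_1[\omega](-x_0)\,y\big).$$
The function $f$ is harmonic in $|z|<3/2$ and vanishes at $0$ together with its gradient. Its second derivatives are bounded by a multiple of the left side of (2.3). Hence $f$ and $\partial f/\partial x_0$ are $O(\eta(1+t)^{-3})$ in this disk.

As in the Cauchy–Kovalevskaya theorem, we let the radius of analyticity vary. With $\rho_0<\rho_1/4$ small, put $\rho(t)=\rho_0(2-(1+t)^{-1/2})$ and
$$\|h\|_{k,j}=\sum_n(1+|n|)^k\sup_{t\ge0}\,(1+t)^je^{\rho(t)|n|}|\hat h_n(t)|.$$
Products are bounded in these norms, with the indices $j$ added, so the power series (2.1) converges in them.

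Solving the orthogonality condition for $w_1$ gives $|w_1|\le C_M(\|h\|_{1,3/2}+\eta)(1+t)^{-3/2}$. Since $\Pi y_*'=0$, the first equation of (2.4) becomes
$$h_t=\mathcal Lh+N,\qquad\|N\|_{0,3}\le C_M(\|h\|_{1,3/2}^2+\eta).$$
On the ball $\|h\|_{1,3/2}+\sup|x_0-x_*|\le C_M\eta$, the Lipschitz constant of $N$ in $(h,x_0)$ is $O_M(\eta)$.

We solve $h(t)=-\int_t^\infty e^{(t-\tau)\mathcal L}N(\tau)\,d\tau$. This integral has $\|\cdot\|_{1,3/2}$ norm at most $C_M\|N\|_{0,3}$. Indeed, for the part containing $e^{(t-\tau)\mathcal L_0}$ we use
$$(1+|n|)\int_t^\infty(1+\tau)^{-3/2}e^{-|n|(\rho(\tau)-\rho(t))}d\tau\le C_M .$$
For the rest we use Lemma 2.1 and $\int_t^\infty(\tau-t)^{1/2}(1+\tau)^{-3}d\tau\le C(1+t)^{-3/2}$.

Since $|u[\omega]|\le C\eta$, the second equation of (2.4) reads
$$\dot x_0=m_*(x_0-x_*)+O_M(|x_0-x_*|^2+\|h\|_{1,3/2}+\eta).$$
We integrate it from $t=\infty$ as well. The two integral equations form a contraction on a ball of radius $O_M(\eta)$, once the norm of $h$ is given a large weight. The continuity in $\omega$ follows from the Arzelà–Ascoli theorem and uniqueness in this ball.

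By (2.2), the field $v^0/M$ is as close as we wish, with derivatives, to $2-8/(1+(\bar z+\sqrt3)^2)$ in $x\ge-1$. This gives (2.5). For the model field, $v_1\ge1$ and $v_2\le0$ when $x\ge1$. On the segment $[0,1]$ it has $v_1\ge0$ and $-\partial_yv_2>0.6$. This gives (2.6). Finally, (2.7) follows from (1.2). ∎

## 3. The boundary value problem for the incoming arc

Write an arc as $\gamma(b,t)=(\phi+i)e^{-s}$, so that $s=\log(1/y)$ and $\phi=x/y$. Its points are trajectories of a field $v$ exactly when
$$s_t=\lambda,\quad\phi_t=2\lambda\phi+E,\qquad\text{where}\quad\lambda=-\frac{v_2}y,\quad E=\frac{v_1+\phi v_2}y.\tag{3.1}$$
In this section the coefficients are prescribed, and constants may depend on $A$.

### 3.1. Labels and norms

At time $t$ we follow only the labels $b\in I(t)=(p(t),q(t))$, where
$$p=3L-2Le^{-t/2},\qquad q=4L+2Le^{-t/2}.$$
The labels in $[3L,4L]$ are never dropped, and they will lie on the stable manifold. Put
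$$V=Le^{t/2},\qquad d_p=e^t(b-p),\qquad d=\min\{d_p,\,e^t(q-b)\},$$
$$\sigma=\min\{1,d\},\qquad\ell=1+\log(1/\sigma).$$
Thus $V=e^t\dot p=-e^t\dot q$. For $\tau\le t$ and $b\in\overline{I(t)}$,
$$d(b,\tau)=e^{\tau-t}d(b,t)+2V(\tau)\big(1-e^{(\tau-t)/2}\big)\ge cV(\tau)\min\{1,t-\tau\}.\tag{3.2}$$
In particular $\ell(b,\tau)\le C+\log_+\frac1{t-\tau}$.

Let $W=1$ on the left half $b<7L/2$, and $W=e^{-t/2}$ on the right half. Set
$$\zeta=\zeta_0(d/W),\qquad\varrho=\varrho_0(d/W).$$
Here $\zeta_0,\varrho_0$ are smooth and nondecreasing, $\zeta_0=0$ on $(-\infty,2]$, $\zeta_0=1$ on $[3,\infty)$, $\varrho_0(r)=r$ near $0$, and $\varrho_0=1$ on $[1,\infty)$. Both $\zeta$ and $\varrho$ are smooth and nonincreasing in $t$, and $|W\zeta_t|\le CV$.

Let $J(b,t)$ be the interval with center $b$ and radius $e^{-t}\sigma/100$. Let $\|f\|_{b,t}$ be the $H^2(-1,1)$ norm of $f$ after $J(b,t)$ is rescaled to $(-1,1)$. These intervals shrink with time, so $\|f\|_{b,t}\le C\|f\|_{b,\tau}$ for $\tau\le t$. For $\tau\ge t$, a covering with bounded overlap gives
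$$\|f\|_{b,t}\le C\sup_{b'\in J(b,t)\cap\operatorname{supp}f}\mathsf r^2\|f\|_{b',\tau},\qquad\mathsf r=\frac{|J(b,t)|}{|J(b',\tau)|}.\tag{3.3}$$

### 3.2. The data and the arc

*Data* are triples $(\lambda_p(t),G(b,t),E(b,t))$ that satisfy, for almost every $t$,
$$M/2\le\lambda_p\le V,\qquad|E|\le A,\qquad\|e^{-t}E_b\|_{b,t}+\|G\|_{b,t}\le A\ell,\tag{3.4}$$
$$\|G\|_{b,t}\le\tfrac1{10}\ \text{ if }d\ge1/\epsilon,\qquad\|G\|_{b,t}\le V^{-1/10}\ \text{ if }d\ge V^{3/4},\tag{3.5}$$
$$\big\|\varrho^{k_n}\ell^{-1}\big(|\partial_b^nE|+e^t|\partial_b^{n-1}G|\big)\big\|_{L^2(I(t))}\le A_n\mu_n(t)\qquad(n\ge4).\tag{3.6}$$
Here $\mu_n(t)=\exp\int_0^t\min\{\beta_n,\sqrt V\}\,d\tau$ with $\beta_n\ge\sqrt L$. The constants $k_n,\beta_n,A_n$ will be chosen inductively, after $L$.

Define $s$ and $\lambda$ by
$$s(b,0)=b,\qquad s_t=\lambda,\qquad\lambda(p(t),t)=\lambda_p(t),\qquad(\lambda-s)_b=e^tG.\tag{3.7}$$
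Explicitly, $s_b=e^t(1+\int_0^tG\,d\tau)$. Then $\lambda$ is found by integration in $b$, and $s$ by integration in $t$. We write $s_p(t)=s(p(t),t)$ and $s_q(t)=s(q(t),t)$.

Put $g=e^{2(s(b,t)-s(b,\tau))}$ and $\mathfrak m_b=-\zeta_\tau(b,\tau)\,d\tau+(1-\zeta(b,0))\delta_0$. The measure $\mathfrak m_b$ vanishes for $b\in[3L,4L]$ and is a probability measure otherwise. Define
$$\phi(b,t)=\int_0^\infty g\,\big(\mathbf 1_{\tau<t}-\zeta(b,\tau)\big)E(b,\tau)\,d\tau+\epsilon\int_{[0,\infty)}g\,W(b,\tau)\,\mathfrak m_b(d\tau).\tag{3.8}$$
This solves $\phi_t=2\lambda\phi+E$. The last term pushes each particle to the right just before its label is dropped.

**Lemma 3.1.** *For all data and all $t\ge0$ the following hold.*

*(i) $\|e^{-t}s_b-1\|_{b,t}\le L^{-1/20}$ and $(M+d_p)/4\le\lambda\le2(V+d_p)$. Both $\dot s_p-\lambda(p,t)$ and $\lambda(q,t)-\dot s_q$ lie in $[V/2,2V]$, and $V\le s_p\le6V$.*

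*(ii) The quantity $|\phi|+\|e^{-t}\phi_b\|_{b,t}$ is at most $C\epsilon$, and at most $CV^{-1/2}$ if $d\ge V^{3/4}/4$. At the endpoints of $I(t)$ we have $\phi\ge\epsilon W/2$. Near the endpoints of $I(0)$ we have $\phi(b,0)=\epsilon$.*

*Proof.* (i) By (3.2), the inequality $d(b,\tau)<V(\tau)^{3/4}$ forces $t-\tau\le CL^{-1/4}$. Hence
$$\int_0^t\|G\|_{b,\tau}\,d\tau\le CL^{-1/10}+CL^{-1/4}\log L,$$
which gives the first bound.

Next, $e^{-t}\lambda_b=e^{-t}s_b+G$ lies in $[1/2,3/2]$ where $d\ge1/\epsilon$. The remaining labels change $\lambda$ by at most $C/\epsilon\ll M$. This gives the bounds on $\lambda$. The last assertions follow from $\dot s_p=\lambda_p+s_b\dot p$, its analogue at $q$, and $s_p(0)=V(0)$.

(ii) We begin with the kernel $g$. Let $\tau\ge t$ and $b\in\overline{I(\tau)}$. By (i) and (3.2), $\lambda(b,\tau')\ge\sqrt{V(\tau')}$ unless $\tau-\tau'\le CV(\tau')^{-1/2}$. For $b\ge7L/2-1$ we also have $\lambda\ge Le^{\tau'}/10$. Therefore
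$$g\le C\exp\Big(-2\int_t^\tau\sqrt V\Big),\qquad g\le\exp\Big(-\frac L5(e^\tau-e^t)\Big)\ \text{ if }b\ge\frac{7L}2-1.\tag{3.9}$$
If $\tau<t$, $b\in\overline{I(t)}$ and $\zeta(b,\tau)<1$, then (3.2) gives $t-\tau\le CW/V$. During this time $\lambda\le CV/W$, so
$$t-\tau\le CW/V,\qquad1\le g\le C.\tag{3.10}$$

Thus the two terms of (3.8) are at most $CV^{-1/2}$ and $C\epsilon$. At an endpoint only $\tau\le t$ contributes, so the first term is $O(W/V)$ and the second is at least $\epsilon W$. If $d(b,0)\le2$, then $\phi(b,0)=\epsilon$.

For the derivative, put $t_1=\max\{t,\tau\}$. By (i) and (3.4), with $g$ evaluated at $b'$,
$$\begin{aligned}\|e^{-t_1}\partial_b(g(\mathbf 1_{\tau<t}-\zeta)E)\|_{b',t_1}&\le Cg\,(\ell(b',\tau)+1/W),\\ \|e^{-t_1}\partial_b(gW\zeta_\tau)\|_{b',t_1}&\le Cg\,V(\tau)/W.\end{aligned}\tag{3.11}$$
By (3.10), the integrals of these bounds over $\tau<t$ are at most $CV^{-1/2}$ and $C$. The atom at $\tau=0$ contributes at most $C\epsilon$ to the norm of $e^{-t}\phi_b$.

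For $\tau>t$ we use (3.3). On the support of $\zeta(\cdot,\tau)$ we have $\sigma\ge W$ and $\ell\le C/W$. By (3.2), $\mathsf r\le Ce^{\tau-t}$ on the left half and $\mathsf r\le Ce^{\tau-t}(1+L(e^\tau-e^t))$ on the right half. By (3.9), the total loss satisfies
$$e^{\tau-t}\mathsf r^2g\le Ce^{t-\tau}g^{1/2}.$$
So the first line of (3.11) contributes at most $CV^{-1/2}$.

The second line contributes at most $C$. On the right half this holds because $V/W=Le^\tau$. On the left half the integrand vanishes on $J(b,t)$ unless $|p(\tau)-b|\le Ce^{-t}$, and $V(\tau)\,d\tau=e^\tau dp(\tau)$.

Finally, let $d(b,t)\ge V^{3/4}/4$. By (3.2), the last integral in (3.8) then involves only $\tau\ge t+cV^{-1/4}$. Its contribution to either bound is at most $CV^2\exp(-cV^{1/4})$. ∎

### 3.3. Higher derivatives

Fix $n\ge4$. Below, $C_n$ depends only on $n$, $L$ and the constants of index less than $n$. A function is *of lower order* if its quadratic mean over every $J(b,t)$ is at most $C_n\varrho^{-C_n}e^{C_nt}$. Note that $|J(b,t)|\ge ce^{-3t/2}\varrho$.

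**Lemma 3.2.** *If $k_n\ge C_n$, then*
$$\big\|\varrho^{k_n}(|\partial_b^ns|+|\partial_b^n\phi|)\big\|_{L^2(I(t))}\le L^{-1/3}A_n\mu_n(t)+C_ne^{C_nt}.$$

*Proof.* By induction, the derivatives of $s,\phi,E$ of orders $1,\dots,n-1$ are of lower order. By the Sobolev inequality, those of order at most $n-2$ obey the same bound pointwise.

We have $\partial_b^ns=\int_0^te^{t-\tau}e^\tau\partial_b^{n-1}G\,d\tau$. For $\tau\le t$ we have $\varrho(b,t)\le\varrho(b,\tau)$ and $\mu_n(\tau)\le e^{-\sqrt L(t-\tau)}\mu_n(t)$. By (3.6) and Minkowski's inequality,
$$\|\varrho^{k_n}\partial_b^ns\|_{L^2}\le CA_n\mu_n(t)\int_0^\infty e^{-(\sqrt L-1)r}\big(1+\log_+\tfrac1r\big)dr\le C\frac{\log L}{\sqrt L}A_n\mu_n(t).$$

Now differentiate (3.8) $n$ times. Consider first the terms with no derivative of $s$ or $E$ of order $n$. Each contains at most one such derivative of order $n-1$. These terms are of lower order by (3.9) and (3.10), since $\sqrt V\to\infty$.

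In the other terms, write $\partial_b^n(s(b,\tau)-s(b,t))=\int_t^\tau\partial_b^n\lambda$ and use Fubini's theorem. Since $\mathfrak m_b$ has mass at most one, they are bounded by
$$C\int\exp\Big(-2\Big|\int_t^\tau\sqrt V\Big|\Big)\big(|\partial_b^nE|+|\partial_b^n\lambda|\big)(b,\tau)\,d\tau.$$
The integral is over $t-C/V\le\tau\le t$, $\tau\geq0$, and over those $\tau>t$ for which $\zeta(b,\tau)\ne0$. In the latter range $\varrho(b,\tau)=1$, $\ell\le1+\tau$ and $\mu_n(\tau)\le\mu_n(t)\exp\int_t^\tau\sqrt V$.

Use $\partial_b^n\lambda=\partial_b^ns+e^\tau\partial_b^{n-1}G$ and apply Minkowski's inequality again. The weighted norm of these terms is at most $C(1+t+\log V)V^{-1/2}A_n\mu_n(t)$. The constant $C$ does not depend on $n$, so the lemma follows for large $L$. ∎

## 4. Comparison of the velocity on the arc with that of the limiting corner

Put $y_p=e^{-s_p}$ and $y_q=e^{-s_q}$. By Lemma 3.1, the arc is a graph $x=X(y,t)$ in the strip $y_q<y<y_p$. Extend $X$ by
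$$X=\begin{cases}\frac\epsilon4e^{-t/2}y,&0<y\le y_q,\\[2pt] \frac\epsilon4\,y\,(20/\epsilon)^{\min\{1,\,4V^{-1}\log(y/y_p)\}},&y_p\le y\le3\eta,\\[2pt] 0,&y>3\eta.\end{cases}$$
Define
$$\mathcal Q(t)=\{y_q<y<y_p,\ X<x<y(2+\log(y_p/y))\},$$
$$\mathcal O(t)=\{z\in\mathcal T(t):x\ge X\}.$$
Since $y_p\le e^{-L-t}$, we have $\mathcal Q\subset\mathcal O$ and $|\mathcal Q|\le\eta^2/2$.

Let $\omega_0(\cdot,t)$ be compactly supported, with $0\le\omega_0\le1$ and $\int\omega_0\le\eta^2/2$. Put
$$\omega=\chi_{\mathcal Q}+\omega_0\chi_{\mathcal O\setminus\mathcal Q},\qquad v=v^0+u[\omega]-u[\omega](0).\tag{4.1}$$
This $\omega$ is admissible. For Theorem 1.1 we take $v^0$ from Lemma 2.2, and for Theorem 1.2 we take $v^0=2M\bar z$. Both choices satisfy (2.5) and (2.6). Set
$$\Lambda(r,t)=m(t)+2\int_{|z'|>r}\frac{x'y'}{|z'|^4}\,\omega\,dz',\qquad\text{so that}\quad|r\Lambda_r|\le1.$$
The first line of the next lemma is a version of Lemma 1.2 of [7] and of the key lemma of [11].

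**Lemma 4.1.** *For $z\in\mathbb C^+$ with $|z|\le e^{-L/2}$, with absolute constants,*
$$v=\Lambda(|z|)\bar z+O(|z|),\qquad-v_2/y=\Lambda(|z|)+O\big(1+\log(|z|/y)\big).$$
*Moreover,*
$$\Lambda(r)\ge M+\tfrac12\log_+\frac{y_p}{\max\{r,y_q\}},\qquad\Lambda(y_p)\le V/2.$$

*Proof.* The kernel of $u[\omega]$ is $\frac i2\big((\bar z-\bar z')^{-1}-(\bar z-z')^{-1}\big)$. For $|z'|>2|z|$, its increment from $z=0$ is $2\bar zx'y'|z'|^{-4}+O(|z|^2|z'|^{-3})$. In the same region $K=2x'y'|z'|^{-4}+O(|z||z'|^{-3})$. The region $|z'|<2|z|$ contributes $O(|z|)$ to the first formula and, by (1.2), $O(1+\log(|z|/y))$ to the second. The error in (2.5) is negligible.

The half-line $x'>ky'$ at height $y'$ contributes $(1+k^2)^{-1}d\log y'$ to $\Lambda$. So each height in the strip with $y'>r$ contributes at least $(1+\phi^2)^{-1}-\frac15\ge\frac12$. The rest of $\omega$ lies in $x'\ge0$, apart from a part that contributes $O(1)$. This proves the lower bound.

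In $\Lambda(y_p)$, the heights $y'<y_p$ contribute $O(1)$. So do the heights $y'>3\eta$, where $x'>1$. The remaining heights contribute at most $V/4+s_p/26\le V/4+6V/26$. ∎

Define $\tilde\lambda$ and $\tilde E$ on the arc by the formulas in (3.1), with the field (4.1). Put $\tilde\lambda_p=\tilde\lambda(p(t),t)$ and $\tilde G=e^{-t}(\tilde\lambda-s)_b$.

**Lemma 4.2.** *The constants $A$ and $k_n,\beta_n,A_n$ can be chosen so that $(\tilde\lambda_p,\tilde G,\tilde E)$ satisfies (3.4)–(3.6) for all data and all $\omega_0$.*

*Proof.* **Step 1: (3.4).** We use only that the norms in Lemma 3.1 are below $10^{-3}$. Hence the constants in this step do not depend on $A$. Lemma 4.1 gives $M/2\le\tilde\lambda_p\le V$.

Fix $(b,t)$. Let $z_0=\gamma(b,t)$, $y_0=\operatorname{Im}z_0$ and $v^\circ=v-\Lambda(y_0)\bar z$. The large coefficient $\Lambda$ cancels from $\tilde E$ and from the derivatives of $\tilde\lambda$, because
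$$\tilde\lambda=\Lambda(y_0)-v^\circ_2/y,\qquad\tilde E=(v^\circ_1+\phi v^\circ_2)/y.\tag{4.2}$$
In $|z|\le3y_0$ the field $v^\circ$ is $O(y_0)$, is incompressible and has bounded curl. The log-Lipschitz estimate therefore gives $|v^\circ(z)-v^\circ(z_0)|\le C\sigma\ell y_0$ in the disk $|z-z_0|\le\sigma y_0/2$. In this disk $\omega$ is the indicator of $\{x>X\}$.

Put $r=\sigma y_0/100$ and rescale:
$$\hat v(\hat z)=\frac{v^\circ(z_0+r\hat z)-v^\circ(z_0)}r,\qquad\Gamma(\alpha)=\frac{\gamma(b-\alpha e^{-t}\sigma/100,\,t)-z_0}r,\quad|\alpha|<6.$$
Then $|\Gamma'-i|\le1/10$ and $\|\Gamma'\|_{H^2}\le C$. Fix $\zeta_1\in C_0^\infty(-6,6)$ equal to $1$ on $[-5,5]$, and write
$$\hat v=P_\Gamma+\mathcal H,\qquad P_\Gamma(\hat z)=\frac12\int\zeta_1(\alpha)\log|\hat z-\Gamma(\alpha)|\,\Gamma'(\alpha)\,d\alpha.\tag{4.3}$$
Since $\Delta v=\pi\nabla^\perp\omega$ in the disk, $\mathcal H$ is harmonic in $|\hat z|<4$. It is bounded there by $C\ell$. Lemma 6.1(a) now gives $\|(\hat v\circ\Gamma)'\|_{H^2(-2,2)}\le C\ell$. By (4.2), this proves (3.4) with an absolute constant $A$.

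**Step 2: (3.5).** Let $d\ge1/\epsilon$, so that $\sigma=\ell=1$. Let $\epsilon_1$ be the sum of $1/d$ and the supremum of $|\phi|+\|e^{-t}\phi_b\|$ over the part of the arc where $|s-s(b,t)|\le d/2$. We claim that
$$\|\tilde G\|_{b,t}\le C\epsilon_1^{1/4}.\tag{4.4}$$
By Lemma 3.1, $\epsilon_1\le C\epsilon$, and $\epsilon_1\le CV^{-1/2}$ if $d\ge V^{3/4}$. So (4.4) implies (3.5).

We first bound the oscillation of $\tilde\lambda-s$ over the heights $y\in[y_0/2,2y_0]$. The field $v^0$ contributes $O(My_0)\le\epsilon_1$. For the contribution of $\omega$, rescale so that $y_0=1$. Moving the point $X(y)+iy$ to $iy$ changes $\int K\omega$ by $O(\epsilon_1\log(1/\epsilon_1))$. By (1.3),
$$\int_Q\big(K(iy,z')-K(i,z')\big)\,dz'=\log(1/y),$$
which exactly cancels the variation of $s$.

It remains to integrate the same kernel against $\omega-\chi_Q$. This kernel is bounded by
$$C\big(|z'-iy|^{-1}+|z'-i|^{-1}\big)(1+|z'|)^{-2}.$$
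In the annulus $e^{-d/4}<|z'|<e^{d/4}$, the definitions of $\mathcal Q$ and $\mathcal O$ show that $\omega=\chi_Q$ outside sectors of total aperture $C\epsilon_1$ around the coordinate axes. These sectors and the complement of the annulus contribute $O(\epsilon_1^{1/2})$. Thus the oscillation is $O(\epsilon_1^{1/2})$.

Now use (4.3) with the arc parametrized by its height, so that $\operatorname{Im}\Gamma(\alpha)=\alpha$. Then $\|\Gamma'-i\|_{H^2}\le C\epsilon_1$. By Lemma 6.1(a), on $(-2,2)$,
$$\tilde\lambda-s=f(\alpha)+O_{H^3}(\epsilon_1).$$
Here $f$ is obtained by replacing $\Gamma$ with $i\alpha$, and its derivatives of orders $1,\dots,6$ are bounded by absolute constants. The oscillation of $f$ is $O(\epsilon_1^{1/2})$, so interpolation gives $\|f'\|_{C^2}\le C\epsilon_1^{1/4}$. Returning to the parameter $b$ proves (4.4).

**Step 3: (3.6).** We use the parametrization of Step 1. The only term of $(\mathcal H\circ\Gamma)^{(n)}$ that contains $\Gamma^{(n)}$ is $\nabla\mathcal H\cdot\Gamma^{(n)}$, and $|\nabla\mathcal H|\le C\ell$.

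Apply Lemma 6.1(b) with the weight $\varphi=\varrho^{k_n}$. Its rescaled $C^2$ norm is at most $C(k_n)\varrho(b,t)^{k_n}$. For $k_n\ge C_n$ and $J=J(b,t)$ we obtain
$$\|\varphi\,\partial_b^n(v^\circ\circ\gamma)\|_{L^2(J)}\le C\ell\,\|\varphi\,\partial_b^n\gamma\|_{L^2(6J)}+C'y_0|J|^{1/2}e^{C_nt}.$$
Here $C$ is independent of $n$, while $C'$ may depend on $C_n$ and $k_n$.

Up to terms of lower order, $\partial_b^n\gamma/y=\partial_b^n\phi-(\phi+i)\partial_b^ns$. Likewise, (4.2) gives
$$|\partial_b^n\tilde E|+|\partial_b^n(\tilde\lambda-s)|\le C\big(|\partial_b^n(v^\circ\circ\gamma)|/y_0+|\partial_b^ns|+|\partial_b^n\phi|\big)$$
up to terms of lower order.

Sum over a cover of $I(t)$ for which the intervals $6J$ have bounded overlap, and use Lemma 3.2. The left side of (3.6) for the new data is at most
$$CL^{-1/3}A_n\mu_n(t)+C'e^{C_nt}.$$
We have $CL^{-1/3}\le1/2$ for all $n$ at once. Fix $k_n\ge C_n$, and then $\beta_n\ge\max\{C_n,\sqrt L\}$. Since $\inf_t\mu_n(t)e^{-\beta_nt}>0$, a large $A_n$ completes the induction. ∎

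## 5. Construction of the patch dynamics and proof of the main theorems

### 5.1. The fixed point

Fix a smooth simply connected domain whose closure lies in
$$\{\epsilon y\le x<4e^{-L},\ 0<y<2e^{-L}\},$$
and which coincides with $\{\epsilon y<x<3e^{-L}\}$ at the heights $e^{-6L}\le y\le e^{-L}$. Given data, obtain $\Omega(0)$ by replacing the left side of this part with the arc $\gamma(\cdot,0)$. By Lemmas 3.1 and 3.2, $\partial\Omega(0)$ is $C^\infty$. Also
$$\mathcal Q(0)\subset\Omega(0)\subset\mathcal O(0),\qquad|\Omega(0)|\le\eta^2/2.$$

The fields (4.1) are uniformly log-Lipschitz, incompressible and tangent to $\mathbb R$. They satisfy $|v|\le\frac R2(1+|z|)$ for some $R=R(M)$.

Let $\mathcal K$ be the set of quadruples $(\lambda_p,G,E,\omega_0)$ in which the first three entries are data and $\omega_0$ is as in Section 4. We require in addition that $\omega_0(t)$ be supported in $|z|\le e^{Rt}$ and that
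$$\Big|\int(\omega_0(t)-\omega_0(\tau))f\,dz\Big|\le Re^{Rt}(t-\tau)\|\nabla f\|_\infty\qquad(\tau\le t).$$
We give the data the topology of distributions. We give $\omega_0$ the topology of weak convergence in $z$, locally uniformly in $t$. Then $\mathcal K$ is nonempty, convex, compact and metrizable.

Let $\Omega(t)$ be the image of $\Omega(0)$ under the flow of $v$. By Lemma 4.2,
$$(\lambda_p,G,E,\omega_0)\mapsto(\tilde\lambda_p,\tilde G,\tilde E,\chi_{\Omega(t)})$$
maps $\mathcal K$ into itself.

This map is continuous. Indeed, (3.7) and (3.8) integrate the data in time. The data are locally equicontinuous in $b$, and the tails of the integrals are uniformly small. So convergence in $\mathcal K$ implies uniform convergence of $s$ and $\phi$ on bounded time intervals.

Consequently $\mathcal Q$ and $\mathcal O$ converge in measure, and $\omega(t)$ converges weakly for each $t$. By Lemma 2.2, $v(\cdot,t)$ converges locally uniformly. Hence $\tilde\lambda$ and $\tilde E$ converge pointwise and boundedly on bounded time intervals, and the flows converge as well.

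The Schauder–Tychonoff theorem gives a fixed point. At this point $\omega_0=\chi_{\Omega(t)}$, $\lambda=\tilde\lambda$ and $E=\tilde E$. By (3.1), the arc consists of trajectories of $v$, so it lies on $\partial\Omega(t)$.

### 5.2. The truncation is inactive

**Lemma 5.1.** *At the fixed point, $\mathcal Q(t)\subset\Omega(t)\subset\mathcal O(t)$ for all $t$. Hence $\omega=\chi_{\Omega(t)}$.*

*Proof.* We determine how trajectories cross each piece of $\partial\mathcal Q$ and $\partial\mathcal O$. Along a trajectory we write $s=\log(1/y)$. The inequalities below hold in a neighborhood of the piece in question.

1. *The arc.* It cannot be crossed, by uniqueness of trajectories.

2. *The lines $y=y_p$ and $y=y_q$, where $|x|/y\le3+\log(y_p/y)$.* By Lemma 4.1, $\dot s$ differs by $O(\log V)$ from the value of $\lambda$ at the corresponding endpoint. By Lemma 3.1(i), trajectories leave the strip here and cannot enter it.

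3. *The graph $x=X$ for $y\le y_q$ and for $y_p\le y\le3\eta$.* Here $\frac d{dt}\log(x/y)=2\Lambda+O(1+y/x)$.
   - For $y\ge y_p$ this is at least $2M-C/\epsilon$. Since $\dot s>0$ and $\dot s_p\le3V$, we have $\frac d{dt}\log(X/y)\le C\log(20/\epsilon)$.
   - For $y\le y_q$ it is at least $cLe^t-Ce^{t/2}/\epsilon>0$, while $X/y$ decreases.

   In both cases trajectories cross from left to right.

4. *The curve $y=\eta e^{x-t}$.* On the part of $\operatorname{supp}\omega$ where $|x'-x|\le1$ we have $y'\le6y$. There (1.2) gives $|K|\le12y|z-z'|^{-1}\max\{y,|z-z'|\}^{-2}$. Elsewhere $|K|\le2$. Hence $|u_2[\omega]|\le Cy$. By (2.6),
$$\frac d{dt}(\log y-x+t)\le-M/2+C<0.$$

5. *The side $x/y=\Phi$ of $\mathcal Q$, where $\Phi=2+s-s_p$.* By Lemma 4.1,
$$\frac d{dt}\log\frac xy\ge2\Lambda-C\log\Phi,\qquad\frac d{dt}\log\Phi\le\Lambda+C\log\Phi.$$
Also $\Lambda\ge M+\frac12(\Phi-2-\log2\Phi)$. So trajectories leave $\mathcal Q$ through this side.

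By Lemma 3.1(ii), the endpoints of the arc lie to the right of the graphs in item 3. Thus a trajectory in $\mathcal O$ that leaves the strip is to the right of these graphs. By item 2, a trajectory in $\mathcal O$ that enters the strip is to the right of the arc. Items 1–4 therefore show that trajectories cannot leave $\mathcal O$.

Items 1, 2 and 5 show that a trajectory in $\mathcal Q(t)$ was in $\mathcal Q$ at all earlier times. The lemma follows from the inclusions at $t=0$. ∎

### 5.3. Proof of Theorem 1.1

We first check that $\kappa=1$. Let $Y(t)=\int_{\Omega(t)}y\,dz$. The kernel $yK(z,z')$ is antisymmetric, so $\dot Y=\int_{\Omega(t)}v^0_2\,dz$. By (2.7) and the inclusion $\Omega(t)\subset\mathcal T(t)$,
$$\dot Y\le CM(1+t)^{-3}Y+CM\eta^3e^{-t/2}.$$
Since $Y(0)\le\eta^3$, we get $Y\le C_M\eta^3<\eta$. Hence $\kappa=1$.

Define $\xi$ by
$$\dot\xi=\varpi u_1[\chi_{D_h}](x_0)+u_1[\omega](0),\qquad\xi(0)=0.$$
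The total velocity of the four patches, minus $\dot\xi$, is $v$. By (2.4) and Lemma 5.1, the sets $\Omega(t)+\xi(t)$ and $D_h-x_0+\xi(t)$, together with their reflections, form a weak solution of (1.1) with $S=0$. By [12] it is the solution with these initial data. Property (d) follows from Lemma 2.2.

We verify (a)–(c) in the moving frame. The label $b=4L$ is never dropped, and Lemma 3.1 gives $s(4L,t)\ge Le^t/2$. So $\partial\Omega(t)$ contains a point at height $y_1\le\exp(-Le^t/2)$. This is the upper bound in (a), with $C_2=L/3$. The lower bound follows from Lemma 1.1 and (2.7).

At that point the tangent makes an angle $O(\epsilon)$ with the vertical. Suppose the curvature of $\partial\Omega(t)$ were everywhere at most $1/(10y_1)$. Following the boundary downward for a length $2y_1$, we would then cross the real axis, which is impossible. This proves (b).

For (c), recall that $s_p\le6Le^{t/2}$ and $s_q\ge Le^t/2$. For large $t$, the heights comparable to $\exp(-e^{\delta t})$ therefore lie in the strip and have $d\ge V^{3/4}$. At these heights $\phi\to0$ and $\log(y_p/y)\to\infty$. Lemma 5.1 now gives (c). ∎

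### 5.4. Proof of Theorem 1.2

Take the fixed point with $v^0=2M\bar z$. Let $\xi$ be the bounded solution of $\dot\xi=2M\xi+u_1[\omega](0)$. Then
$$v(z-\xi,t)+\dot\xi=2M\bar z+u[\omega](z-\xi).$$
So $\Omega(t)+\xi(t)$ and its reflection solve (1.1) with $S=2M(x,-y)$. Properties (a)–(c) follow exactly as above. ∎

## 6. Appendix: the contour integral on a nearly straight arc

Let $P=P_\Gamma\circ\Gamma$, with $P_\Gamma$ as in (4.3). Let $P^0$ be the same function for $\Gamma(\alpha)=i\alpha$, which is smooth. Norms of $\Gamma$ are taken on $(-6,6)$ and norms of $P$ on $(-2,2)$.

**Lemma 6.1.** *Suppose that $|\Gamma'-i|\le1/10$ and $\|\Gamma'\|_{H^2}\le C_0$.*

*(a) $\|(P-P^0)'\|_{H^2}\le C\|\Gamma'-i\|_{H^2}$.*

*(b) For $n\ge4$, $\Gamma\in H^n$ and $\varphi\in C^2[-6,6]$,*
$$\|\varphi P^{(n)}\|_{L^2}\le C\|\varphi\Gamma^{(n)}\|_{L^2}+C(n)\|\varphi\|_{C^2}(1+\|\Gamma\|_{H^{n-1}})^n.$$

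*The constant $C$ depends only on $C_0$.*

*Proof.* Put $\Gamma_\beta(\alpha)=\int_0^1\Gamma'(\alpha+\tau\beta)\,d\tau$, so that $|\Gamma_\beta|\ge9/10$. Then
$$P'(\alpha)=-\frac12\,\mathrm{p.v.}\!\int\zeta_1(\alpha+\beta)\,\Gamma'(\alpha+\beta)\operatorname{Re}\frac{\Gamma'(\alpha)}{\Gamma_\beta(\alpha)}\,\frac{d\beta}\beta.\tag{6.1}$$
If $k(\alpha,\beta)$ is supported in $|\beta|\le8$ and $0\le\tau\le1$, then
$$\Big\|\mathrm{p.v.}\!\int k(\alpha,\beta)f(\alpha+\tau\beta)\frac{d\beta}\beta\Big\|_{L^2}\le C\|f\|_{L^2}\sup_\alpha\|k(\alpha,\cdot)\|_{C^{1/2}}.\tag{6.2}$$
To see this, replace $k$ by $k(\alpha,0)\mathbf 1_{|\beta|<1}$. This gives a truncated Hilbert transform, and the difference has an integrable kernel.

The derivatives of (6.1) are sums of averages, over the parameters $\tau$, of integrals of the form (6.2). In each of them we take $f$ to be the highest derivative of $\Gamma$ that occurs.

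For (a), the other factors contain at most $\Gamma''\in H^1\subset C^{1/2}$. Every term contains a factor $\Gamma''$ or $\Gamma'''$, or else differs from the corresponding term of $P^0$ by a kernel that is $O(\|\Gamma'-i\|_{C^{1/2}})$. This proves (a).

For (b), consider first a term without $\Gamma^{(n)}$. It has at most one factor of order $n-1$, and its other factors lie in $H^1$. Such terms are covered by the last summand.

The derivative $\Gamma^{(n)}$ appears only when all $n-1$ derivatives fall on one of $\Gamma'(\alpha+\beta)$, $\Gamma'(\alpha)$, $\Gamma_\beta(\alpha)$. The number of these terms does not depend on $n$, and neither do the $C^1$ norms of their kernels $k$. In each of them write
$$\varphi(\alpha)\Gamma^{(n)}(\alpha+\tau\beta)=(\varphi\Gamma^{(n)})(\alpha+\tau\beta)+\beta\,\frac{\varphi(\alpha)-\varphi(\alpha+\tau\beta)}{\tau\beta}\,\partial_\beta\big[\Gamma^{(n-1)}(\alpha+\tau\beta)\big].$$
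Apply (6.2) to the first part. In the second part the factor $\beta$ cancels the singularity, and integration by parts in $\beta$ bounds it by $C\|\varphi\|_{C^2}\|\Gamma^{(n-1)}\|_{L^2}$. ∎
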